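\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\M}{\mathsf M}
\begin{document}
\title{Exact Computations with Toeplitz, Hankel, Vandermonde and Cauchy Matrices below $n\log^2n$ Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The classical exact algorithms for multipoint evaluation, interpolation, polynomial GCD and structured linear systems use $O(\M(n)\log n)$ field operations, where $\M(n)$ is the cost of multiplying polynomials. For half a century this has left a gap between about $n\log^2n$ and Strassen's lower bound $\Omega(n\log n)$ for evaluation and interpolation. We close the gap, up to a power of $\log\log n$, over every field of fixed positive characteristic. Our deterministic algorithms use $O(n\log n\,(\log\log n)^4)$ field operations to multiply any Vandermonde or Cauchy matrix by a vector, to solve linear systems of the Toeplitz, Hankel, Vandermonde and Cauchy types, to compute extended GCDs and to decode Reed--Solomon codes. They rest on an encoding of polynomials under which a product or a truncation costs only $O(n(\log\log n)^4)$ operations. We obtain it by running the Fast Multipole Method over formal power series, with knots taken from the torsion of a Carlitz module. Over the complex field we prove a weaker result by another method: every Vandermonde or Cauchy matrix with fixed knots, as well as its inverse, can be applied to a vector exactly in $O(n\log^{1.582}n)$ operations.
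\end{abstract}

\section{Introduction}\label{s1}

\begin{table}[ht]
\caption{Field operations for exact computations of size $n$}
\label{t1}
\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c}
Task & Classical bound & This paper\\ \hline
\multicolumn{3}{c}{\em Any field of fixed characteristic $p>0$, no preprocessing}\\ \hline
Vandermonde or Cauchy product & $O(\M(n)\log n)$ & $O(n\log n(\log\log n)^4)$\\
Systems of the four types & $O(\M(n)\log n)$ & $O(n\log n(\log\log n)^4)$\\
Extended GCD, Pad\'e approximation & $O(\M(n)\log n)$ & $O(n\log n(\log\log n)^4)$\\ \hline
\multicolumn{3}{c}{\em The complex field, arbitrary fixed knots}\\ \hline
Vandermonde or Cauchy product, system & $O(n\log^2n)$ & $O(n\log^{1.582}n)$
\end{tabular}
\end{center}
\end{table}

Table \ref{t1} lists the basic tasks for structured matrices and polynomials. A Toeplitz or Hankel matrix is multiplied by a vector at the cost $O(\M(n))$ of a polynomial product. The tasks of the table have cost a factor $\log n$ more. The bound $O(\M(n)\log n)$ was proved for evaluation and interpolation in \cite{BM74}, for the GCD in \cite{M73}, for Toeplitz systems and their generalizations in \cite{BGY80}, \cite{BA80}, \cite{M80}, and for Cauchy matrices in \cite{G88}. All these algorithms traverse a tree of depth $\log n$ and pay for a full multiplication at each level. In the other direction, Strassen \cite{S73} proved that evaluation and interpolation at $n$ variable points need $\Omega(n\log n)$ operations.

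Pan showed that the four matrix structures can be transformed into one another, so that an algorithm for one class serves them all \cite{P90}. In \cite{P13} he combined such transformations with the Fast Multipole Method (FMM) of \cite{GR87} and obtained nearly linear time {\em approximation} algorithms. He asked for further transformations that exploit the FMM and for the removal of the remaining logarithmic factors.

For {\em exact} computation the progress has been modest. Van der Hoeven \cite{H16} saved a factor of order $\log\log n$ in Chinese remaindering with fixed moduli. Recent work on the GCD and on structured systems improves the leading constant \cite{NST26} or gives deterministic algorithms for general displacement rank \cite{KN26}, and keeps the factor $\M(n)\log n$. Over the complex field the Fourier transform can now be computed in $O(n\log^{1-\delta}n)$ operations \cite{O26}, with $\delta\approx0.003$ \cite{YL26}. This lowers the exponent $2$ by the same $\delta$.

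We show that the FMM also accelerates exact computation. Over every field of fixed positive characteristic we replace $\M(n)\log n$ by $n\log n(\log\log n)^4$ in all the tasks of Table \ref{t1} (Theorems \ref{thvc} and \ref{thsys}). We make no assumption on the knots, on genericity or on roots of unity in the field. For evaluation and interpolation the bound is optimal up to the factor $(\log\log n)^4$ (Corollary \ref{coopt}).

We do not speed up a single multiplication. Instead we encode the input once, run the whole tree on encoded polynomials, and decode the output. An encoded product or truncation costs $O((\log\log n)^4)$ operations per coefficient (Theorem \ref{tharith}). The encoding combines three ideas.
\begin{itemize}\itemsep=0pt
\item We cut a long polynomial into short polynomials in a variable $t$ and treat them as the coefficients of a polynomial in $x$. We evaluate the latter at knots in $\F_p[[t]]$ that cluster hierarchically. The FMM then moves values between two sets of such knots, exactly modulo a power of $t$.
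\item Multiplication makes the coefficients longer, and so we must carry. This normally requires an inverse transform. Our knots are polynomial functions of one another, and we use this to reach a representation that permits carrying after only $O(\log\log n)$ rounds of the FMM.
\item The same changes of knots split a polynomial into its low and high parts, from which we derive exact truncation.
\end{itemize}

The ingredients have a history. Our knots are torsion points of a rescaled Carlitz module \cite{H74}, and our basis is a digit basis in the sense of \cite{C00}. The transform of Section \ref{scode} is an additive analogue of Nussbaumer's polynomial transform \cite{N80}, with butterflies like those of \cite{C89}. Harvey and van der Hoeven \cite{HH21} used approximate resampling to make such a transform applicable within one integer multiplication. Staying in the transformed domain was proposed for modular arithmetic in \cite{SK09}, and it improves constant factors in \cite{NST26}.

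The second idea needs positive characteristic. Over the complex field we prove less: for knots fixed in advance we lower the exponent of $\log n$ from $2$ to any number above $e/(e-1)=1.5819\dots$ (Theorem \ref{thcomplex}). All our results are asymptotic, and we make no claim about practical sizes.

The next section collects definitions and introduces the knots. Section \ref{sfmm} develops the FMM over power series, Section \ref{scode} defines the encoding, and Section \ref{sarith} supplies its arithmetic. We apply it to matrices and polynomials in Section \ref{sappl}. Section \ref{scomplex} treats the complex field and does not use Sections \ref{sfmm} to \ref{sarith}. Section \ref{scnc} concludes.

\section{Definitions and basic facts}\label{sdef}

\subsection{Polynomial arithmetic}\label{spoly}

We count arithmetic operations and zero tests in a field $K$. As usual in algebraic complexity, we do not count index manipulation. We write $\lfloor A/B\rfloor$ for the quotient of the division of polynomials.

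Over any commutative ring, polynomials of degree less than $n$ can be multiplied in $\M(n)=O(n\log n\log\log n)$ operations \cite{CK91}. Division by a monic polynomial and inversion of a series with invertible constant term cost $O(\M(n))$. The classical tree algorithms use $O(\log n)$ rounds of such operations, of total degree $O(n)$ per round, to multiply $n$ linear factors, to add $n$ simple fractions, or to evaluate a polynomial at $n$ points \cite[Chapters 9 and 10]{GG13}. By Kronecker substitution, a product of degree $n$ over $K[t]/(t^m)$ costs $O(\M(mn))$ operations in $K$.

\subsection{Structured matrices}\label{smat}

Write $V_{\bf s}=(s_i^j)_{i,j=0}^{n-1}$, $C_{\bf s,r}=(1/(s_i-r_j))_{i,j=0}^{n-1}$ and $D_{\bf s}=\diag(s_i)$. Let $J$ be the reflection matrix, ${\bf e}_n$ the last coordinate vector, and $Z_c$ the down-shift matrix with the entry $c$ in its upper right corner. Put $Z_c({\bf a})=\sum_ia_iZ_c^i$. The following identities hold over any field (cf.\ \cite{P13}), where $R(z)=\prod_j(z-r_j)$:
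\begin{align}
C_{\bf s,r}&=\diag(R(s_i))^{-1}V_{\bf s}V_{\bf r}^{-1}\diag(R'(r_j)),\label{eqcv}\\
D_{\bf s}V_{\bf s}-V_{\bf s}Z_c&=(s_i^n-c)_i\,{\bf e}_n^T.\label{eqvd}
\end{align}

Let $F$ and $G$ have $\delta$ columns ${\bf f}_j$ and ${\bf g}_j$. The pair $(F,G)$ is a {\em generator of length} $\delta$ for a matrix $M$ of the following types.
\begin{itemize}\itemsep=0pt
\item {\em Toeplitz type:} $Z_1M-MZ_0=FG^T$. Then $M=\sum_jZ_1({\bf f}_j)Z_0(J{\bf g}_j)$.
\item {\em Hankel type:} $MJ$ is of Toeplitz type.
\item {\em Vandermonde type:} $D_{\bf s}M-MZ_c=FG^T$, with distinct $s_i$ and $s_i^n\ne c$. Then $M=\diag(s_i^n-c)^{-1}\sum_j\diag({\bf f}_j)V_{\bf s}Z_c(J{\bf g}_j)$.
\item {\em Cauchy type:} $D_{\bf s}M-MD_{\bf r}=FG^T$, with $2n$ distinct knots. Then $M=\sum_j\diag({\bf f}_j)C_{\bf s,r}\diag({\bf g}_j)$.
\end{itemize}
Toeplitz and Hankel matrices have generators of length $2$.

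\subsection{A digit basis and its knots}\label{sknots}

From here through Section \ref{sappl} the field $K$ has characteristic $p>0$, and implied constants may depend on $p$. Let $\cO=K[[t]]$, with valuation $v$. Define
$$\psi(x)=\frac{x^p-x}{t},\qquad x_0=x,\qquad x_{i+1}=\psi(x_i).$$
The map $\psi$ is $\F_p$-linear. The polynomial $x_k$ has degree $p^k$ in $x$ and constant derivative $(-1/t)^k$.

For $j=\sum_ij_ip^i$ with $0\le j_i<p$, put $\phi_j=\prod_ix_i^{j_i}$. This polynomial has degree $j$. Let $\cP_k$ be the $K[t]$-span of $\phi_0,\dots,\phi_{p^k-1}$. We call $k$ the {\em level}. The {\em height} $\hgt f$ of $f\in\cP_k$ is the largest degree in $t$ of its coefficients in this basis.

\begin{lemma}\label{lemul}
If $f,g\in\cP_k$, then $fg\in\cP_k+x_k\cP_k\subseteq\cP_{k+1}$ and $\hgt(fg)\le\hgt f+\hgt g+k$.
\end{lemma}
\begin{proof}
In a product $\phi_i\phi_j$, reduce the exponents of $x_0,\dots,x_{k-1}$ in turn by means of $x_l^p=x_l+tx_{l+1}$. When we reach $x_l$, its exponent $a$ is at most $2p-1$, including a possible carry. We have $x_l^a=x_l^{a-p+1}+tx_l^{a-p}x_{l+1}$ for $p\le a\le2p-2$, and $x_l^{2p-1}=x_l+t(1+x_l^{p-1})x_{l+1}$. So each position gives a monomial at most one factor $t$ and passes on at most one carry.
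\end{proof}

The map $\psi$ sends $\F_p[[t]]$ into itself. The {\em digits} of $\lambda\in\F_p[[t]]$ are the residues $x_i(\lambda)\bmod t$ for $i=0,1,\dots$. For $y\in\F_p[[t]]$ define the set of knots
$$X_k(y)=\{\lambda\in\F_p[[t]]:~x_k(\lambda)=y\}.$$

\begin{lemma}\label{leknots}
(i) Every word in $\F_p^k$ is the sequence of the first $k$ digits of exactly one point of $X_k(y)$. All these points can be computed modulo $t^m$ in $O(p^km\log m)$ operations.

(ii) If the digits of $\lambda$ and $\mu$ first differ in position $i$, then $v(\lambda-\mu)=i$.

(iii) The matrix $(\phi_j(\lambda))$, for $\lambda\in X_k(y)$ and $j<p^k$, is invertible over $\cO$.
\end{lemma}
\begin{proof}
For each $\gamma\in\F_p$ the equation $\lambda^p-\lambda=ty$ has exactly one solution $\lambda\equiv\gamma\bmod t$. The iteration $\lambda\leftarrow\lambda^p-ty$ finds it modulo $t^m$ in $O(\log m)$ steps of cost $O(m)$. Induction on $k$ gives (i). If $\lambda\equiv\mu\bmod t$, then $v(\psi(\lambda)-\psi(\mu))=v(\lambda-\mu)-1$, which gives (ii). Modulo $t$, the matrix in (iii) is the $k$th Kronecker power of the Vandermonde matrix on $\F_p$.
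\end{proof}

\section{The multipole method over power series}\label{sfmm}

\begin{theorem}\label{thmove}
Let $m\ge\max\{k,2\}$, let $y,y'\in\F_p[[t]]$ be given to precision $O(m)$, and let $f$ be an $\cO$-linear combination of $\phi_0,\dots,\phi_{p^k-1}$. Given the values of $f$ on $X_k(y)$ modulo $t^m$, one can compute its values on $X_k(y')$ modulo $t^m$ in $O(p^km\log^3m)$ operations.
\end{theorem}
\begin{proof}
We may assume that $y\not\equiv y'\bmod t$, for otherwise we pass through $y+1$. Call the points $\lambda\in X_k(y)$ sources and the points $\mu\in X_k(y')$ targets. Lagrange's formula gives
$$f(\mu)=(-1)^k(y'-y)\sum_\lambda\frac{t^kf(\lambda)}{\mu-\lambda}.$$
By Lemma \ref{leknots} we have $v(\mu-\lambda)\le k$, so the Cauchy matrix $(t^k/(\mu-\lambda))$ has entries in $\cO$. It remains to multiply this matrix by a vector $(w_\lambda)$ modulo $t^m$.

{\em Clusters.} Put $\kappa=\min\{k,\lceil\log_pm\rceil\}$ and $D=p^\kappa<pm$. A cluster $B$ of depth $i\le k-\kappa$ consists of the sources and targets that have $i$ prescribed first digits. The clusters form a $p$-ary tree, and each leaf has $D$ sources and $D$ targets. Choose a source $c_B\in B$ as the center. Every point of $B$ equals $c_B+t^i\xi$ for a local coordinate $\xi\in\cO$.

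{\em Pairs in one leaf.} For a target with coordinate $\xi$, the sources of its own leaf contribute
$$t^\kappa\sum_\lambda\frac{w_\lambda}{\xi-\xi_\lambda}=\frac{t^\kappa H(\xi)}{R(\xi)},\qquad R(X)=\prod_\lambda(X-\xi_\lambda).$$
For $1\le j\le\kappa$, exactly $p^{\kappa-j}$ of these sources satisfy $v(\xi-\xi_\lambda)\ge j$, and none does for $j>\kappa$. Hence $v(R(\xi))<D$. So it suffices to form $H$ and $R$ and to evaluate them at the $D$ targets modulo $t^{m+D}$. The tree algorithms do this in $O(Dm\log^3m)$ operations per leaf. If $\kappa=k$, we are done. Otherwise $D\ge m$, and there are $O(p^k/m)$ clusters.

{\em Upward pass.} Work in $\cO/(t^m)$. The moments $M_{B,j}$ of a cluster are defined by
$$\sum_{j<m}M_{B,j}X^j=\sum_{\lambda\in B}\frac{w_\lambda}{1-\xi_\lambda X}\bmod X^m.$$
At a leaf we compute them by adding the fractions. The coordinates in $B$ and in a child $B'$ are related by $\xi=\gamma+t\xi'$ with $\gamma\in\cO$. Therefore $B'$ contributes
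\begin{equation}\label{eqm2m}
\sum_{j<m}M_{B',j}\,(tX)^j(1-\gamma X)^{-j-1}\bmod X^m
\end{equation}
to the moments of $B$.

{\em Siblings.} Let $B'\ne B''$ be children of a cluster of depth $i$. Then $\gamma=(c_{B'}-c_{B''})/t^i$ is a unit. A target in $B'$ with coordinate $\xi$ and a source in $B''$ with coordinate $\eta$ differ by $t^i(\gamma+t\xi-t\eta)$. Modulo $t^m$, the sources of $B''$ thus contribute
\begin{equation}\label{eqm2l}
t^{k-i}\sum_{j<m}M_{B'',j}\,t^j(\gamma+t\xi)^{-j-1}
\end{equation}
to this target. In the expansion of (\ref{eqm2l}) the coefficient of $\xi^l$ is divisible by $t^l$. So (\ref{eqm2l}) is a polynomial in $\xi$ of degree less than $m$ over $\cO/(t^m)$.

{\em Downward pass.} Attach the zero polynomial to the root. The polynomial of a child $B'$ is that of its parent, taken at $\gamma+t\xi'$, plus the polynomials (\ref{eqm2l}) for the siblings of $B'$. Finally evaluate the polynomial of each leaf at its targets. This counts every pair of a source and a target in distinct leaves exactly once.

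{\em Cost.} The substitution and the sums (\ref{eqm2m}) and (\ref{eqm2l}) all have the form $\sum_{j<m}a_jL_1^jL_2^{m-1-j}$ for linear polynomials $L_1$ and $L_2$, possibly followed by a division of series by $L_2^m$. Repeated halving of the sum evaluates it in $O(\log m)$ rounds of products of total degree $O(m)$. The cost is $O(\M(m^2)\log m)=O(m^2\log^3m)$ per cluster, as required.
\end{proof}

\section{A transformation of values into codes}\label{scode}

The values of $f\in\cP_k$ at the knots are infinite series, and cutting them off produces the values of a polynomial of enormous height. Next we transform the values into a vector of {\em polynomials} in $t$, whose degree reflects the height of $f$. The degree of a vector is the largest degree of its entries.

\begin{theorem}\label{thcode}
There are $K[t]$-linear bijections $U_k:\cP_k\to K[t]^{p^k}$ with the following properties.

(i) $|\deg U_kf-\hgt f|\le pk^2$ for all $f\ne0$.

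(ii) For $m\ge\max\{k,2\}$, the vector $U_kf\bmod t^m$ and the values of $f$ on $X_k(1)$ modulo $t^m$ can be computed from each other in $O(p^km\log^4m)$ operations.
\end{theorem}
We call $U_kf$ the {\em code} of $f$.

\begin{proof}
For $k\le1$ let $U_kf$ be the coefficient vector of $f$. Then (i) is trivial and (ii) follows from Lemma \ref{leknots}(iii). For $k\ge2$ put $a=\lfloor k/2\rfloor$ and $b=\lceil k/2\rceil$. Take a new variable $y$, put $y_i=x_i(y)$, and write uniquely
$$f(x)=F(x,x_a),\qquad F(x,y)=\sum_{j<p^a}\phi_j(x)f_j(y),\qquad f_j\in\cP_b.$$
Here $\hgt f=\max_j\hgt f_j$.

{\em Definition of $U_k$.} Let $\cA$ be the module $\cP_b$ in the variable $y$, with products reduced modulo $y_b-1$. By Lemma \ref{lemul} this is a ring, in which multiplication by an element of height $0$ raises heights by at most $b$. In $\cA$ we have $y_b=1$ and $y_{b+1}=0$. For $0\le i\le a$ let $\Gamma_i$ be the $\F_p$-span of the $i$ elements $y_{b-i+1},\dots,y_b$. Its nonzero elements have height $0$. For $i\ge1$ the map $\psi$ sends $\Gamma_i$ onto $\Gamma_{i-1}$ with kernel $\F_p$. In particular $\phi_j(\eta)\in\cA$ for $\eta\in\Gamma_a$. Define
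$$g_\eta=F(\eta,y)\in\cA,\qquad U_kf=(U_bg_\eta)_{\eta\in\Gamma_a}.$$

{\em Proof of (i).} Write $F(x)=\sum_{c<p}x^cF_c(\psi(x))$, where each $F_c$ is an $\cA$-linear combination of the $\phi_j$ with $j<p^{a-1}$. On a coset $\eta+\F_p\subseteq\Gamma_a$ we have
$$F(\eta+\gamma)=\sum_{c<p}(\eta+\gamma)^cF_c(\psi(\eta)),\qquad\gamma\in\F_p.$$
These $p$ equations are inverted by the identity
$$\sum_{c<p}X^cF_c(\psi(\eta))=\sum_{\gamma\in\F_p}F(\eta+\gamma)\bigl(1-(X-\eta-\gamma)^{p-1}\bigr).$$
In both directions the coefficients are polynomials over $\F_p$ in $\eta$ of degree less than $p$. So the values of $F$ on $\Gamma_a$ and those of all $F_c$ on $\Gamma_{a-1}$ correspond bijectively, and the heights change by at most $(p-1)b$. After $a$ such steps we find that $f\mapsto(g_\eta)_\eta$ is a bijection that changes the height by at most $(p-1)ab\le pk^2/4$. Since $b\le2k/3$, we have $pk^2/4+pb^2\le pk^2$, and (i) follows by induction.

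{\em Proof of (ii).} The set $X_k(1)$ is the disjoint union of the sets $X_a(\xi)$ for $\xi\in X_b(1)$. On $X_a(\xi)$ the polynomial $f$ agrees with $F(x,\xi)$. Apply Theorem \ref{thmove} for every $\xi$ to obtain the values of $F(x,\xi)$ on $X_a(0)$.

For a fixed $\xi$, the map $\eta\mapsto\eta(\xi)$ is a bijection of $\Gamma_a$ onto $X_a(0)$. Indeed, $\psi^a$ annihilates $\Gamma_a$, so the image lies in $X_a(0)$. If $\eta\ne0$, then some $\psi^i(\eta)$ is a nonzero element of $\F_p$, and so $\eta(\xi)\ne0$. Both sets have $p^a$ elements.

Hence the computed values are, up to a fixed permutation, the values $F(\eta(\xi),\xi)=g_\eta(\xi)$ of the polynomials $g_\eta$ on $X_b(1)$. Now recur on each $g_\eta$. The recursion has depth $O(\log k)$. Each layer handles $p^k$ values at the cost $O(p^km\log^3m)$, and every step can be reversed at the same cost.
\end{proof}

\begin{corollary}\label{coops}
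Let $W\ge\max\{pk^2,2\}$, and consider polynomials of height $O(W)$ given by their codes. The following can be done exactly in $O(p^kW\log^4W)$ operations.

(i) {\em Joining and splitting:} pass from $f_0,\dots,f_{p-1}\in\cP_k$ to $f=\sum_cf_cx_k^c\in\cP_{k+1}$, or back.

(ii) {\em Multiplication:} pass from $f,g\in\cP_k$ to $fg\in\cP_{k+1}$.
\end{corollary}
\begin{proof}
All outputs have height $O(W)$. By Theorem \ref{thcode} it is enough to find their values modulo $t^m$ for a suitable $m=O(W)$.

The set $X_{k+1}(1)$ is the union of the $p$ sets $X_k(y)$ for $y\in X_1(1)$. On $X_k(y)$ the polynomial $f$ agrees with $\sum_cy^cf_c$. To join, move the values of every $f_c$ to every $X_k(y)$ by Theorem \ref{thmove} and form these sums. To split, move the values of each sum to $X_k(1)$ and solve a $p\times p$ Vandermonde system at each knot. Its matrix is invertible over $\cO$, because the points $y$ are distinct modulo $t$.

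For (ii), raise $f$ and $g$ to level $k+1$ by joining them with zeros, and multiply their values on $X_{k+1}(1)$.
\end{proof}

Repeated joining also yields the codes of $1$, of $x$ and of $\prod_{i<k}(x_i^{p-1}-1)$ within the same bound, since the costs form a geometric series.

\section{Fast arithmetic with encoded polynomials}\label{sarith}

We now compute with polynomials in $K[z]$ of degree $O(N)$. Put
$$k_*=\lceil\log_2N\rceil+c_0,\qquad W=6pk_*^2,\qquad\Lambda=\log^4W=O((\log\log N)^4).$$
Every procedure below starts at a level at most $\log_2N+O(1)$ and raises it by a bounded amount. We take the constant $c_0$ so large that no level exceeds $k_*$.

Let $\pi$ be the ring homomorphism that substitutes $z$ for $t$ and $z^W$ for $x$, and put $Q_k=\pi(x_k)$. Then $Q_0=z^W$ and $Q_{k+1}=(Q_k^p-Q_k)/z$. For $k\le k_*$ it follows that $Q_k$ is a monic polynomial divisible by $z^{W-k}$. Its degree $d_k$ satisfies
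$$d_0=W,\qquad d_{k+1}=pd_k-1,\qquad p^k(W-1)\le d_k\le p^kW.$$
Thus $\pi$ maps $\cP_k$ into $K[z]$. Since $(p-1)\sum_{i<k}d_i=d_k-W+k$, we have
\begin{equation}\label{eqdeg}
\deg\pi(f)\le\hgt f+d_k-W+k\qquad(f\in\cP_k).
\end{equation}
We say that $f$ {\em represents} the polynomial $\pi(f)$. In this section all elements of $\cP_k$ are given by their codes.

\subsection{Carrying and division}

\begin{lemma}\label{lecarry}
Given $f\in\cP_k$ of height at most $5W$, one can compute a representative of $\pi(f)$ of height at most $2W$ and level at most $k+7$ in $O(d_k\Lambda)$ operations.
\end{lemma}
\begin{proof}
If $k=0$, first raise the level to $1$. Write $U_kf={\bf a}'+t^W{\bf a}''$ with $\deg{\bf a}'<W$. By Theorem \ref{thcode}, the vectors ${\bf a}'$ and ${\bf a}''$ are the codes of some $f',f''\in\cP_k$ with
$$f=f'+t^Wf'',\qquad\hgt f'\le W+pk^2,\qquad\hgt f''\le\hgt f-W+2pk^2.$$
The polynomial $f'+xf''\in\cP_{k+1}$ also represents $\pi(f)$, and Corollary \ref{coops} gives its code. Because $2pk^2+k\le W/2$, Lemma \ref{lemul} bounds its height by $\max\{2W,\hgt f-W/2\}$. Repeat this step six times.
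\end{proof}

\begin{lemma}\label{lediv}
Given $f\in\cP_{k+1}$ of height at most $2W$, one can compute representatives of $\pi(f)\bmod Q_k$ in $\cP_k$ and of $\lfloor\pi(f)/Q_k\rfloor$ in $\cP_{k+1}$, both of height at most $2W$, in $O(d_k\Lambda)$ operations.
\end{lemma}
\begin{proof}
By splitting and joining write $f=f_0+x_kf'$ with $f_0\in\cP_k$. Put $\rho=\lfloor\pi(f_0)/Q_k\rfloor$. By (\ref{eqdeg}) we have $\deg\rho\le W+k$. The identity $x_k=t^{-k}x\prod_{i<k}(x_i^{p-1}-1)$ shows that
$$q_k=t^{W-k}\prod_{i<k}(x_i^{p-1}-1)\in\cP_k$$
represents $Q_k$, and $q_k$ has height $W-k$. Hence $f_0-\rho(t)q_k$ represents the remainder and $f'+\rho(t)$ represents the quotient. Both have height at most $2W$. Once $\rho$ is known, we obtain their codes by $K[t]$-linearity.

It remains to compute $\rho$. For $g\in\cP_l$ put $\rho_l(g)=\lfloor\pi(g)/Q_l\rfloor$. If $l\ge1$, split $g=\sum_cg_cx_{l-1}^c$. Then
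$$\frac g{x_l}-\frac{t\,g_{p-1}}{x_{l-1}}=\frac{t\,\bigl(g_{p-1}+\sum_{c\le p-2}g_cx_{l-1}^c\bigr)}{x_{l-1}^p-x_{l-1}}.$$
By (\ref{eqdeg}), the image of the right-hand side under $\pi$ has degree at most $\hgt g+l-W-d_{l-1}$. This is negative if $d_{l-1}>3W\ge\hgt g$, and then
$$\rho_l(g)=\rho_{l-1}(t\,g_{p-1}).$$
Start from $g=f_0$ and apply this rule as long as $d_{l-1}>3W$. The height stays below $2W+k\le3W$, and the costs decrease geometrically. We stop at a level $l=O(1)$. There we split $g$ completely, read off its coefficients, and divide two explicit polynomials of degree $O(W)$.
\end{proof}

\subsection{The encoding}

Let $k(n)$ be the least $k$ with $d_k\ge n$. An $n$-{\em encoding} of a polynomial $A\in K[z]$ of degree less than $n$ is the code of a representative of $A$ of level $k(n)$ and height at most $2W$. It consists of $O(n)$ elements of $K$ for $n>W$. For $n\le W$ the only representative of level $0$ is $A(t)$, and we store its $n$ coefficients. So short polynomials are kept in their usual form.

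\begin{theorem}\label{tharith}
After a set-up of $O(N\Lambda\log N)$ operations, the following holds for all powers of two $n=O(N)$.

(i) Given $n$-encodings of $A$ and $B$, one can compute an $n$-encoding of $A\pm B$ and $2n$-encodings of $A$ and $AB$ in $O(n\Lambda)$ operations.

(ii) Given a $2n$-encoding of $A$, one can compute $n$-encodings of $A\bmod z^n$ and $\lfloor A/z^n\rfloor$ in $O(n\Lambda)$ operations.

(iii) The coefficients of a polynomial and an $n$-encoding of it can be computed from each other in $O(n\Lambda\log n)$ operations.
\end{theorem}
\begin{proof}
If all degree bounds are at most $W$, use the algorithms of Section \ref{spoly}. Otherwise $d_{k(n)}=O(n)$.

(i) To add, add the codes. To raise the level, join with zeros. To lower the level of a representative of a polynomial of degree less than $d_k$ from $k+1$ to $k$, take its remainder modulo $Q_k$ by Lemma \ref{lediv}. To multiply, apply Corollary \ref{coops}, which gives a height of at most $4W+k\le5W$. Then apply Lemma \ref{lecarry} and lower the level to $k(2n)$.

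Part (i) already lets us encode. Compute the encodings of all $z^{2^j}$ by repeated squaring, and apply the formula $A=A_0+z^{n/2}A_1$ recursively. This takes $O(n\Lambda\log n)$ operations.

(ii) We use Barrett's method \cite{B86}. Let $k=k(2n)$ and write $Q_k=z^nI_n+R$ with $\deg R<n$. The difference
$$\frac A{z^n}-\frac{AI_n}{Q_k}=\frac{AR}{z^nQ_k}$$
has negative degree, because $\deg A<2n\le d_k$. Hence $\lfloor A/z^n\rfloor=\lfloor AI_n/Q_k\rfloor$. Moreover $\deg(AI_n)\le2d_k-1-n<d_{k+1}$. So we can represent $AI_n$ at level $k+1$ as in (i) and get the quotient from Lemma \ref{lediv}. One more product and a subtraction give $A\bmod z^n$. Finally we lower the levels.

The set-up encodes the polynomials $z^n$ and $I_n$ for all powers of two $n=O(N)$ with $2n>W$. The recurrence for $Q_k$ gives the coefficients of $I_n$ in $O(n)$ operations. The total cost is $\sum_nO(n\Lambda\log n)=O(N\Lambda\log N)$.

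(iii) We have described encoding. To decode, apply (ii) recursively.
\end{proof}

\begin{remark}\label{reslp}
All constants in these algorithms lie in $\F_p$, and the algorithms neither branch on the input nor divide by it. For $K=\F_2$ they are Boolean circuits of the stated sizes.
\end{remark}

\section{Fast exact computations with structured matrices and polynomials}\label{sappl}

Throughout this section $N=n$, and
$$T(n)=n\log n\,(\log\log n)^4.$$
Note that $\M(n)=O(T(n))$. So we may perform a bounded number of products and divisions of degree $O(n)$ in the usual form.

\subsection{Vandermonde and Cauchy matrices}\label{svc}

\begin{theorem}\label{thvc}
Let $K$ have fixed characteristic $p>0$. Given ${\bf s},{\bf r},{\bf u}\in K^n$, one can compute in $O(T(n))$ operations the coefficients of $\prod_i(z-s_i)$ and the product of ${\bf u}$ with any of the matrices $V_{\bf s}$, $V_{\bf s}^T$, $V_{\bf s}^{-1}$, $V_{\bf s}^{-T}$, $C_{\bf s,r}$ and $C_{\bf s,r}^{-1}$ that is defined.
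\end{theorem}
\begin{proof}
{\em Adding fractions.} Pad the data with zero knots and zero weights, so that their number is a power of two. This only multiplies the two polynomials at the root by a known power of $z$. Place the knots at the leaves of a complete binary tree. For a node $\nu$ put
$$R_\nu=\prod_{i\in\nu}(z-s_i),\qquad H_\nu=\sum_{i\in\nu}\frac{u_iR_\nu}{z-s_i}.$$
If $\nu$ has children $\nu'$ and $\nu''$, then
\begin{equation}\label{eqtree}
R_\nu=R_{\nu'}R_{\nu''},\qquad H_\nu=H_{\nu'}R_{\nu''}+H_{\nu''}R_{\nu'}.
\end{equation}
Evaluate these formulas on encodings. By Theorem \ref{tharith} each level costs $O(n\Lambda)$. Decode the polynomials $R$ and $H$ at the root. The expansion
\begin{equation}\label{eqexp}
\frac HR=\sum_{j\ge0}\Bigl(\sum_iu_is_i^j\Bigr)z^{-j-1}
\end{equation}
gives $V_{\bf s}^T{\bf u}$ after one division of series.

{\em Evaluation.} We use the scaled remainder tree of \cite{BLS03}, \cite{B04}. Let $A=\sum_ju_jz^j$. For a node with $m$ leaves put $S_\nu=\lfloor z^m(A\bmod R_\nu)/R_\nu\rfloor$. This polynomial lists the coefficients of $z^{-1},\dots,z^{-m}$ in $A/R_\nu$. Since $A/R_{\nu'}=(A/R_\nu)R_{\nu''}$ and $\deg R_{\nu''}=m/2$, we have
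$$S_{\nu'}=\lfloor(S_\nu R_{\nu''}\bmod z^m)/z^{m/2}\rfloor.$$
Compute $S_\nu$ at the root by one division, encode it, and descend by this formula. Each level costs $O(n\Lambda)$. At the leaves we obtain the values $A(s_i)$, that is, $V_{\bf s}{\bf u}$.

{\em The other matrices.} Let $R=\prod_i(z-s_i)$, without padding, and evaluate $R'$ at the knots. The vector $V_{\bf s}^{-1}{\bf u}$ lists the coefficients of the polynomial $H$ for the weights $u_i/R'(s_i)$. By (\ref{eqexp}), the vector $V_{\bf s}^{-T}{\bf u}$ has the entries $H(s_i)/R'(s_i)$, where now $H$ is the polynomial part of $R\sum_{j<n}u_jz^{-j-1}$. We get $C_{\bf s,r}{\bf u}$ by adding the fractions $u_j/(z-r_j)$ and evaluating the numerator and the denominator at the $s_i$. Equation (\ref{eqcv}) handles $C_{\bf s,r}^{-1}$.
\end{proof}

Over an infinite field, Strassen's degree bound shows that a straight-line program needs $\Omega(n\log n)$ multiplications and divisions to compute $V_{\bf s}{\bf u}$, $V_{\bf s}^{-1}{\bf u}$ or the coefficients of $\prod_i(z-s_i)$ from indeterminates ${\bf s}$ and ${\bf u}$ (see \cite{S73}, \cite[Chapter 8]{BCS97}). Our algorithms for these tasks are straight-line programs, and so we obtain the following result.

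\begin{corollary}\label{coopt}
Over every infinite field of positive characteristic, the arithmetic complexity of multipoint evaluation, of interpolation and of the elementary symmetric functions is $n(\log n)^{1+o(1)}$.
\end{corollary}

\subsection{Linear systems and the GCD}\label{ssys}

We recall the algorithm for approximant bases of \cite{BL94}, \cite{GJV03}; see \cite{JNV20} for arbitrary shifts. Let $E$ be a matrix over $K[z]$ of fixed size and let $\sigma$ be a power of two. Given integers $n_i$, the {\em shifted degree} of a row vector ${\bf q}$ is $\max_i(\deg q_i-n_i)$. The algorithm returns a basis $B$, of degree at most $\sigma$, for the module $\{{\bf q}:~{\bf q}E\equiv0\bmod z^\sigma\}$, together with the shifted degrees of its rows. The basis is reduced for the shift. This implies that the solutions of negative shifted degree are spanned over $K$ by those multiples $z^j{\bf b}$ of rows of $B$ that have negative shifted degree.

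For $\sigma=1$ the algorithm uses $O(1)$ operations. For $\sigma>1$ it proceeds as follows.
\begin{enumerate}\itemsep=0pt
\item Compute a basis $B_1$ of order $\sigma/2$ for $E\bmod z^{\sigma/2}$.
\item Form $E'=\lfloor(B_1E\bmod z^\sigma)/z^{\sigma/2}\rfloor$.
\item Compute a basis $B_2$ of order $\sigma/2$ for $E'$, with the shift given by the shifted row degrees of $B_1$.
\item Return $B_2B_1$ and the shifted row degrees found in Step 3.
\end{enumerate}
Outside the case $\sigma=1$ it uses only the operations of Theorem \ref{tharith}, a bounded number of times per call. So on encodings it runs in $O(T(\sigma))$ operations.

\begin{theorem}\label{thsys}
Let $K$ have fixed characteristic $p>0$. Each of the following tasks can be solved deterministically in $O(T(n))$ operations.

(i) Given a generator of bounded length for an $n\times n$ matrix $M$ of Toeplitz, Hankel, Vandermonde or Cauchy type and a vector ${\bf w}$, solve $M{\bf u}={\bf w}$ or report that there is no solution.

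(ii) Compute the GCD and the B\'ezout cofactors of two polynomials of degree at most $n$, or solve a problem of rational reconstruction or Pad\'e approximation of degree $n$.

(iii) Decode a Reed--Solomon code of length $n$, with arbitrary evaluation points, up to half its minimum distance.
\end{theorem}
\begin{proof}
(i) First let $M$ be of Toeplitz type. Let $a_j$, $b_j$, $u$ and $w$ be the polynomials with the coefficient vectors ${\bf f}_j$, $J{\bf g}_j$, ${\bf u}$ and ${\bf w}$. By Section \ref{smat}, the equation $M{\bf u}=\gamma{\bf w}$ holds for a scalar $\gamma$ if and only if there are polynomials $c_j$, $c_j'$ and $c$ of degree less than $n$ such that
$$b_ju=c_j+z^nc'_j\quad(1\le j\le\delta),\qquad\sum_ja_jc_j=\gamma w+(z^n-1)c.$$
All terms have degree less than $2n$. So we may read these equations modulo $z^\sigma$, for the least power of two $\sigma\ge2n$. This is an approximant problem of fixed size, with $n_i=1$ for the unknown $\gamma$ and $n_i=n$ for the others. A solution with $\gamma\ne0$ exists if and only if some row of the basis has negative shifted degree and $\gamma\ne0$. Such a row gives the solution ${\bf u}/\gamma$.

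For the Hankel type multiply by $J$. For the other two types we apply Pan's transformations \cite{P90}, \cite{P13}. If $M$ is of Cauchy type, put $M'=V_{\bf s}^{-1}MV_{\bf r}$. Equation (\ref{eqvd}) gives
$$Z_1M'-M'Z_0=V_{\bf s}^{-1}FG^TV_{\bf r}-V_{\bf s}^{-1}(s_i^n-1)_i\,{\bf e}_n^TM'+V_{\bf s}^{-1}M(r_i^n)_i\,{\bf e}_n^T.$$
If $M$ is of Vandermonde type, put $M'=V_{\bf s}^{-1}M$. Then
$$Z_1M'-M'Z_0=V_{\bf s}^{-1}FG^T-V_{\bf s}^{-1}(s_i^n-1)_i\,{\bf e}_n^TM'+M'(Z_c-Z_0).$$
In both cases $M'$ is of Toeplitz type with a generator of length $\delta+2$. By Section \ref{smat} and Theorem \ref{thvc}, we can compute this generator and transform the right-hand side and the solution in $O(T(n))$ operations.

(ii) These tasks reduce, in $O(\M(n))$ operations, to one approximant basis for a $2\times1$ matrix at any sufficiently large order $O(n)$; see \cite[Theorem 1 and Corollary 1]{NST26}. The weak Popov form used there is obtained from a reduced basis in $O(n)$ operations \cite[Lemma 2]{NST26}.

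(iii) Gao's decoder \cite{G03} consists of one product of linear factors, one interpolation, one rational reconstruction and one division.
\end{proof}

\section{Fixed knots over the complex field}\label{scomplex}

In characteristic zero we lack the knots of Section \ref{sknots}. We can still postpone most Fourier transforms when the multipliers in (\ref{eqtree}) are known in advance. A {\em linear program} here means a straight-line program of additions and multiplications by constants. The constants may depend on the knots, and we do not count their computation.

\begin{theorem}\label{thcomplex}
Let $K$ contain primitive $2^j$th roots of unity for all $j$, and fix $\epsilon>0$. For any distinct knots, each of the matrices $V_{\bf s}$, $V_{\bf s}^T$, $V_{\bf s}^{-1}$, $V_{\bf s}^{-T}$, $C_{\bf s,r}$ and $C_{\bf s,r}^{-1}$ can be applied to a vector by a linear program with $O(n(\log n)^{e/(e-1)+\epsilon})$ operations.
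\end{theorem}
\begin{proof}
It suffices to compute the linear map ${\bf u}\mapsto H$ defined by (\ref{eqtree}) for $n=2^L$. Indeed, $V_{\bf s}^{-1}$ and $V_{\bf s}^T$ reduce to it as in the proof of Theorem \ref{thvc}. The transposition principle \cite[Chapter 13]{BCS97} then gives $V_{\bf s}$ and $V_{\bf s}^{-T}$, and (\ref{eqcv}) gives the rest. A node has {\em level} $\ell$ if it has $2^\ell$ leaves.

{\em Blocks.} Fix an integer $q\ge2$ and a power of two $c\ge q+1$. Let $h_0=L$, and let $h_1\ge\dots\ge h_q=1$ be powers of two with $h_1=O(\sqrt L)$, to be chosen below. Process the first $\ell_0$ levels by ordinary FFT multiplication, where $h_1\le\ell_0<2h_1$ and $h_1$ divides $L-\ell_0$. This costs $O(nh_1^2)=O(nL)$.

Divide the other levels into blocks of depth $1$, with $h_1$ levels each. Divide each block of depth $i<q$ into blocks of depth $i+1$, with $h_{i+1}$ levels each. For a block of depth $i$, let $\ell_1\le\dots\le\ell_i$ be the starting levels of the enclosing blocks and of the block itself. For $1\le m\le i$ put
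$$W_m=c\,2^{\ell_m},\qquad\sigma_{1,i}=1,\qquad\sigma_{m+1,i}=2^{\ell_m}h_i/h_m.$$
These are powers of two, and $\sigma_{m,i}$ divides $\sigma_{m+1,i}$.

{\em Lifts.} On entering and on leaving a block of depth $i$, we represent each $H_\nu$ of the current level $\ell$ by a {\em lift}. This is a polynomial in $Y_1,\dots,Y_i$ of total degree less than $2^\ell$ that turns into $H_\nu$ when we set all $Y_m=z$. All exponents of $Y_m$ in it are multiples of the {\em step} $\sigma_{m,i}$. We store a lift by its coefficients with respect to $Y_i$ and by its values with respect to $Y_1,\dots,Y_{i-1}$. The values are taken where $Y_m^{\sigma_{m,i}}$ runs over the roots of unity of order $W_m/\sigma_{m,i}$. They determine the lift as long as its degree in $Y_m$ is less than $W_m$, which we verify below. The lifts of one level occupy
\begin{equation}\label{eqsize}
O\Bigl(n\prod_{m<i}\frac{W_m}{\sigma_{m+1,i}}\Bigr)=O\Bigl(n\prod_{m<i}\frac{h_m}{h_i}\Bigr)
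\end{equation}
elements of $K$.

{\em A block of depth $q$} is a single level. Lift each multiplier $R_\nu$ by expanding its exponents in the mixed radix with place values $\sigma_{1,q},\dots,\sigma_{q,q}$. The lifted multiplier has degree less than $\sigma_{m+1,q}$ in $Y_m$ for $m<q$, and its values are constants of the program. Apply the FFT in $Y_q$, evaluate the second formula of (\ref{eqtree}) pointwise, and apply the inverse FFT.

{\em A block of depth $i<q$} is processed in four steps.
\begin{enumerate}\itemsep=0pt
\item Apply the FFT in $Y_i$. Introduce $Y_{i+1}$ with exponent $0$, and pass to the finer steps $\sigma_{m,i+1}$. The latter only copies values.
\item Process the $h_i/h_{i+1}$ subblocks.
\item For $m=i,i-1,\dots,1$, {\em coarsen} $Y_{m+1}$: replace $Y_{m+1}^j$ by $Y_{m+1}^{j-j'}Y_m^{j'}$, where $j'=j\bmod\sigma_{m+1,i}$.
\item Apply the inverse FFT in $Y_i$, and substitute $Y_i$ for $Y_{i+1}$.
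\end{enumerate}
Coarsening preserves the total degree and the represented polynomial. The exponent $j'$ is a multiple of $\sigma_{m+1,i+1}$, and hence of the current step $\sigma_{m,i+1}$ of $Y_m$. So the block returns lifts of the required form.

Coarsening has linear cost. For $m=i$ it multiplies the coefficients of $Y_{i+1}$ by known values of $Y_i^{j'}$ and adds them in groups. For $m<i$, multiply pointwise by $\sum_{j'}(Y_m/Y_{m+1})^{j'}$, where $j'$ runs over the multiples of $\sigma_{m+1,i+1}$ in $[0,\sigma_{m+1,i})$. Then keep the terms whose exponent of $Y_{m+1}$ is a multiple of $\sigma_{m+1,i}$. This amounts to averaging the values over the points at which $Y_{m+1}^{\sigma_{m+1,i}}$ is the same.

{\em No overflow.} A block of depth $m<q$ starts with a degree less than $2^{\ell_m}$ in $Y_m$. It contains $h_m$ multiplications, and each adds less than $\sigma_{m+1,q}=2^{\ell_m}/h_m$ to this degree. For every $i$ with $m\le i<q$ it contains $h_m/h_i$ coarsenings of $Y_{m+1}$ at depth $i$, and each adds less than $2^{\ell_m}h_i/h_m$. So the degree stays below $(q+1)2^{\ell_m}\le W_m$. The degree in $Y_q$ stays below $2^{\ell_q+1}\le W_q$ by the bound on the total degree.

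{\em Cost.} The FFTs at depth $i$ have length $W_i/\sigma_{i,i}=2^{O(h_{i-1})}$, and there are at most $L/h_i$ blocks of this depth. The costs of copying and coarsening are dominated by those of a subblock. By (\ref{eqsize}) the total cost is
$$O\Bigl(nL\sum_{i=1}^q\frac{h_{i-1}\cdot h_1h_2\cdots h_{i-1}}{h_i^{\,i}}\Bigr).$$
Put $S=\sum_{j=1}^q1/j!$ and $a_i=1-S^{-1}\sum_{j=1}^i1/j!$, so that $a_0=1$, $a_1<1/2$ and $a_q=0$. Let $h_i$ be the largest power of two not exceeding $L^{a_i}$. The $i$th term of the sum is $O(L^{E_i})$ for $E_i=a_{i-1}+a_1+\dots+a_{i-1}-ia_i$. We have $E_1=1/S$ and
$$E_{i+1}-E_i=(i+1)(a_i-a_{i+1})-(a_{i-1}-a_i)=0.$$
The cost is therefore $O(nL^{1+1/S})$, and $S$ tends to $e-1$ as $q$ grows.
\end{proof}

\begin{remark}
The choice $q=2$ already gives $O(n\log^{5/3}n)$ operations, and $q=7$ gives the bound of Table \ref{t1}.
\end{remark}

\section{Conclusions}\label{scnc}

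In fixed positive characteristic, the trees behind the superfast algorithms need not pay for a Fourier transform at every level. An FMM over power series lets us multiply, carry and truncate encoded polynomials at a cost of $O((\log\log n)^4)$ per coefficient. This determines the arithmetic complexity of evaluation and interpolation over infinite fields of such characteristic up to a power of $\log\log n$. Through the transformations of matrix structures, the same upper bound holds for linear systems of all four types.

We have not obtained this bound in characteristic zero, or uniformly in $p$. The obstacle is Theorem \ref{thcode}, which needs knots that both cluster hierarchically and are polynomial functions of one another. In characteristic zero Theorem \ref{thcomplex} covers only fixed knots, and so it says nothing about the GCD or about Toeplitz systems with variable entries. It remains open whether these tasks can be solved in $n(\log n)^{1+o(1)}$ operations over the complex field, and whether the factor $(\log\log n)^4$ can be removed in positive characteristic.

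\begin{thebibliography}{NST26}\small\itemsep=0pt
\bibitem[B86]{B86} P. Barrett, Implementing the Rivest Shamir and Adleman public key encryption algorithm on a standard digital signal processor, {\em Proc. CRYPTO}, 1986.
\bibitem[B04]{B04} D. J. Bernstein, Scaled remainder trees, manuscript, 2004.
\bibitem[BA80]{BA80} R. R. Bitmead, B. D. O. Anderson, Asymptotically fast solution of Toeplitz and related systems of linear equations, {\em Linear Algebra Appl.} 34, 1980.
\bibitem[BCS97]{BCS97} P. B\"urgisser, M. Clausen, M. A. Shokrollahi, {\em Algebraic Complexity Theory}, Springer, 1997.
\bibitem[BGY80]{BGY80} R. P. Brent, F. G. Gustavson, D. Y. Y. Yun, Fast solution of Toeplitz systems of equations and computation of Pad\'e approximants, {\em J. Algorithms} 1, 1980.
\bibitem[BL94]{BL94} B. Beckermann, G. Labahn, A uniform approach for the fast computation of matrix-type Pad\'e approximants, {\em SIAM J. Matrix Anal. Appl.} 15, 1994.
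\bibitem[BLS03]{BLS03} A. Bostan, G. Lecerf, \'E. Schost, Tellegen's principle into practice, {\em Proc. ISSAC}, 2003.
\bibitem[BM74]{BM74} A. Borodin, R. Moenck, Fast modular transforms, {\em J. Comput. System Sci.} 8, 1974.
\bibitem[C89]{C89} D. G. Cantor, On arithmetical algorithms over finite fields, {\em J. Combin. Theory A} 50, 1989.
\bibitem[C00]{C00} K. Conrad, The digit principle, {\em J. Number Theory} 84, 2000.
\bibitem[CK91]{CK91} D. G. Cantor, E. Kaltofen, On fast multiplication of polynomials over arbitrary algebras, {\em Acta Inform.} 28, 1991.
\bibitem[G88]{G88} A. Gerasoulis, A fast algorithm for the multiplication of generalized Hilbert matrices with vectors, {\em Math. Comp.} 50, 1988.
\bibitem[G03]{G03} S. Gao, A new algorithm for decoding Reed--Solomon codes, in {\em Communications, Information and Network Security}, Kluwer, 2003.
\bibitem[GG13]{GG13} J. von zur Gathen, J. Gerhard, {\em Modern Computer Algebra}, 3rd ed., Cambridge, 2013.
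\bibitem[GJV03]{GJV03} P. Giorgi, C.-P. Jeannerod, G. Villard, On the complexity of polynomial matrix computations, {\em Proc. ISSAC}, 2003.
\bibitem[GR87]{GR87} L. Greengard, V. Rokhlin, A fast algorithm for particle simulations, {\em J. Comput. Phys.} 73, 1987.
\bibitem[H74]{H74} D. R. Hayes, Explicit class field theory for rational function fields, {\em Trans. AMS} 189, 1974.
\bibitem[H16]{H16} J. van der Hoeven, Faster Chinese remaindering, HAL technical report, 2016.
\bibitem[HH21]{HH21} D. Harvey, J. van der Hoeven, Integer multiplication in time $O(n\log n)$, {\em Ann. of Math.} 193, 2021.
\bibitem[JNV20]{JNV20} C.-P. Jeannerod, V. Neiger, G. Villard, Fast computation of approximant bases in canonical form, {\em J. Symbolic Comput.} 98, 2020.
\bibitem[KN26]{KN26} S. Khichane, V. Neiger, Matrices with displacement structure: a deterministic approach for linear systems and nullspace bases, arXiv:2603.02425, 2026.
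\bibitem[M73]{M73} R. Moenck, Fast computation of GCDs, {\em Proc. STOC}, 1973.
\bibitem[M80]{M80} M. Morf, Doubling algorithms for Toeplitz and related equations, {\em Proc. ICASSP}, 1980.
\bibitem[N80]{N80} H. J. Nussbaumer, Fast polynomial transform algorithms for digital convolution, {\em IEEE Trans. ASSP} 28, 1980.
\bibitem[NST26]{NST26} V. Neiger, M. Safey El Din, K. Tran, Refined complexity bounds for rational reconstruction and XGCD through Pad\'e approximants and Cauchy interpolants, arXiv:2609.21051, 2026.
\bibitem[O26]{O26} OpenAI, An explicit power saving for the exact discrete Fourier transform, preprint, 2026.
\bibitem[P90]{P90} V. Y. Pan, On computations with dense structured matrices, {\em Math. Comp.} 55, 1990.
\bibitem[P13]{P13} V. Y. Pan, Transformations of matrix structures work again II, arXiv preprint, 2013.
\bibitem[S73]{S73} V. Strassen, Die Berechnungskomplexit\"at von elementarsymmetrischen Funktionen und von Interpolationskoeffizienten, {\em Numer. Math.} 20, 1973.
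\bibitem[SK09]{SK09} G. Saldaml{\i}, \c{C}. K. Ko\c{c}, Spectral modular arithmetic for cryptography, in {\em Cryptographic Engineering}, Springer, 2009.
\bibitem[YL26]{YL26} Z. Yao, S. Liu, A numerical refinement of an exact discrete Fourier transform bound, arXiv:2611.01257, 2026.
\end{thebibliography}
\end{document}
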